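\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmS}{Stein's dimension free maximal theorem}
\newtheorem{pr}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Exp}{Exp}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\M}{\mathcal M}

\begin{document}

\title[Dimension free bounds on compact symmetric spaces]{Dimension free bounds for the Hardy-Littlewood maximal operator on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hardy-Littlewood maximal operator; dimension free bounds; compact symmetric space; compact Lie group; spherical function}
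\subjclass[2020]{42B25; 43A85; 43A90; 53C35}

\begin{abstract}
We show that, for every $p>1$, the centered Hardy-Littlewood maximal operator of an irreducible compact Riemannian symmetric space is bounded on $L^p$ by a constant depending on $p$ alone. This extends Stein's Euclidean theorem to all compact simple Lie groups and to the Grassmannians of every rank. The main step is a decay estimate for spherical functions whose order improves with the dimension. We conclude with applications to product spaces and to group actions.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

On a complete Riemannian manifold $X$ of dimension $n$, the centered Hardy-Littlewood maximal operator is given by
\[
\M f(x)=\sup_{r>0}\frac1{|B(x,r)|}\int_{B(x,r)}|f(y)|\,dy,\quad x\in X,
\]
where $B(x,r)$ is the geodesic ball and $|\cdot|$ the Riemannian volume. For $X=\mathbb R^n$, covering arguments yield $L^p$ bounds which are exponential in $n$. Stein discovered in 1982 that this growth is an artefact of the method \cite{St2,SS}.

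\begin{thmS}
For $1<p\leqslant+\infty$, the norm of $\M$ on $L^p(\mathbb R^n)$ is bounded independently of $n$.
\end{thmS}

This phenomenon has since been found for convex bodies, in a range of $p$ depending on the body (see \cite{Bo1,Bo2,Ca,Mu} and the survey \cite{DGM}), for vector-valued functions \cite{DK}, on the Heisenberg groups \cite{Zi,GG}, and recently on $\mathbb Z^n$ \cite{HNW,JS}.

Much less is known on curved manifolds, as Li points out in \cite{Li1}. He obtains there dimension free bounds on the real and complex hyperbolic spaces, by a method which relies on the spectral gap and adapts to harmonic $AN$ groups. In positive curvature, Knopf \cite{Kn} showed that the weak type $(1,1)$ constant of the sphere is $O(n)$ (see \cite{Li2} for a correction). For a general compact symmetric space, the best estimate we are aware of comes from the theorem of Naor and Tao \cite{NT} on microdoubling spaces, and gives an $L^p$ norm of order $(n\log n)^{1/p}$. In particular, it seems to have remained open whether Stein's theorem holds on the groups $SO(m)$, $SU(m)$ and $Sp(m)$, or on Grassmannians of growing rank.

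We answer this question. A compact Riemannian symmetric space is called \emph{irreducible} if its universal cover is irreducible and not flat. It need not be simply connected. Every compact connected simple Lie group, with a bi-invariant metric, is such a space.

\begin{thm}\label{main}
Let $1<p\leqslant+\infty$ and let $X$ be an irreducible compact symmetric space. If $f\in L^p(X)$, then
\[
\|\M f\|_{L^p(X)}\leqslant C(p)\|f\|_{L^p(X)},
\]
where $C(p)$ depends neither on $X$ nor on $f$.
\end{thm}

Our starting point is the scheme used by Deleaval and Kriegler in \cite{DK}, which goes back to Stein and to Rubio de Francia \cite{RdF}. A ball average is written, by descent, as a mean over rotations of weighted averages on subspaces. The maximal operator is cut into dyadic frequency pieces. Each piece satisfies a crude estimate with a fixed polynomial loss, and a Hilbertian estimate with a gain whose order grows with the dimension. Interpolation then settles all dimensions above a threshold depending on the exponent, and a covering lemma settles the others.

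Three difficulties appear on a compact symmetric space. A generic geodesic is dense in a maximal flat torus, so that one cannot descend to a bounded dimension. There are no dilations. Finally, the balls which matter may reach far beyond the injectivity radius. We descend to a maximal flat all the same, but we keep the supremum outside the mean over rotations. The weight produced by the descent is uniformly log-concave, and this gives the crude estimate by a transport argument. The Hilbertian estimate rests on the following result, in which $\varphi_\lambda$ is the spherical function of highest weight $\lambda$ and $\rho$ is the half-sum of the positive roots (see Sections \ref{prel} and \ref{decay}). When $X$ is a group, the $\varphi_\lambda$ are the normalized irreducible characters.

\begin{thm}\label{sph}
Let $N\geqslant1$ be an integer and let $X$ be an irreducible compact symmetric space of dimension $n\geqslant(24N)^2$, with base point $o$. For every spherical function $\varphi_\lambda$ of $X$ and every $0<r\leqslant\operatorname{diam}X$, we have
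\[
\frac1{|B(o,r)|}\int_{B(o,r)}|\varphi_\lambda(x)|\,dx\leqslant C(N)\Bigl(1+\frac{r^2\langle\lambda,\rho\rangle}n\Bigr)^{-N},
\]
where $C(N)$ is independent of $X$, $\lambda$ and $r$.
\end{thm}

Theorem \ref{main} has the following consequences.

\begin{thm}\label{app}
Let $1<p<+\infty$. There is a constant $C(p)$ with the following properties.
\begin{enumerate}
\item[(i)] If $X=\mathbb R^d\times X_1\times\dots\times X_m$, where the $X_i$ are irreducible compact symmetric spaces, then $\M$ has norm at most $C(p)^{m+1}$ on $L^p(X)$.
\item[(ii)] If a compact connected simple Lie group, with a bi-invariant metric, acts measurably on a $\sigma$-finite measure space $\Omega$ and preserves the measure, then
\[
\biggl\|\sup_{r>0}\frac1{|B(e,r)|}\int_{B(e,r)}|f(g\,\cdot)|\,dg\biggr\|_{L^p(\Omega)}\leqslant C(p)\|f\|_{L^p(\Omega)}.
\]
\end{enumerate}
\end{thm}

Every simply connected symmetric space of nonnegative curvature is of the form (i). We do not know whether the dependence on $m$ can be removed.

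The paper runs as follows. Section \ref{prel} gathers what we need on the heat semigroup and on the geometry of $X$, including the descent formula. Theorem \ref{sph} is proved in Section \ref{decay}. In Section \ref{smooth}, we replace the balls by smoothed averages and establish the Hilbertian and the crude estimates for them. These are combined in Section \ref{proof} to give Theorem \ref{main}, and Section \ref{appl} contains the proof of Theorem \ref{app}. Throughout, $C$ is an absolute constant and $C(\cdot)$ depends only on the parameters shown.

\section{Preliminary results}\label{prel}

\subsection*{The heat semigroup}
Let $\Delta\leqslant0$ be the Laplace-Beltrami operator. We write $T_s=e^{s\Delta}$ and $T^*f=\sup_{s>0}T_s|f|$.

\begin{pr}\label{heat}
Let $1<p\leqslant2$. On every compact connected Riemannian manifold and for every $s>0$, we have
\[
\|T^*f\|_p+\Bigl\|\Bigl(\int_0^{+\infty}y\,|\Delta T_yf|^2dy\Bigr)^{\frac12}\Bigr\|_p+s\|\Delta T_sf\|_p+\sqrt s\,\|\nabla T_sf\|_p\leqslant C(p)\|f\|_p.
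\]
\end{pr}

\begin{proof}
The first three estimates hold for all symmetric diffusion semigroups, with constants depending only on $p$ (see Chapters III and IV in \cite{St1}). The last one is known as well \cite{CD}, and we recall the argument. We may assume that $f\geqslant0$ and $h=T_sf>0$. By H\"older's inequality and an integration by parts,
\[
\|\nabla h\|_p^2\leqslant\|h\|_p^{2-p}\int|\nabla h|^2h^{p-2}=-\frac{\|h\|_p^{2-p}}{p-1}\int h^{p-1}\Delta h\leqslant\frac{\|h\|_p\|\Delta h\|_p}{p-1},
\]
and the third estimate applies.
\end{proof}

\subsection*{The descent formula}
From now until Section \ref{appl}, $X=G/K$ is an irreducible compact symmetric space of dimension $n$. Here $G$ is the identity component of the isometry group and $K$ is the stabilizer of $o$. We refer to \cite{He1} for the structure theory. All invariant measures are normalized to have mass one, and we put $|x|=d(o,x)$ and $V(r)=|B(o,r)|$.

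Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, and let $\Exp v=\exp(v)o$ for $v\in\fp$. The group $K$ acts irreducibly on $\fp$. Our statements are invariant under scaling of the metric, so we may assume that it is induced by the scalar product $\langle\cdot,\cdot\rangle$ on $\fg$ equal to $-\frac12$ times the Killing form. If $(Y_i)$ is an orthonormal basis of $\fp$, we then have
\begin{equation}\label{killing}
\sum_i|[Y_i,U]|^2=|U|^2\quad(U\in\fp),\qquad\sum_i|[Y_i,U]|^2\leqslant2|U|^2\quad(U\in\fk).
\end{equation}
The first relation says that the Ricci tensor equals the metric. The theorems of Myers and of Bishop-Gromov thus give
\begin{equation}\label{BG}
\operatorname{diam}X\leqslant\pi\sqrt n,\qquad V(R)\leqslant(R/r)^nV(r)\quad(0<r\leqslant R).
\end{equation}

Let $\fa\subset\fp$ be a maximal abelian subspace, of dimension $q$, which we identify with its dual. Let $\Sigma^+\subset\fa$ be a set of positive restricted roots. Thus, for $H\in\fa$, the operator $-(\ad H)^2$ on $\fp\ominus\fa$ has the eigenvalues $\alpha(H)^2$, $\alpha\in\Sigma^+$, with multiplicities $m_\alpha$. We set
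\[
\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha,\qquad\delta=\max_{\alpha\in\Sigma^+}|\alpha|.
\]
By \eqref{killing}, and since every element of $\fp$ is conjugate to an element of $\fa$,
\begin{equation}\label{roots}
\sum_{\alpha\in\Sigma^+}m_\alpha\alpha(H)^2=|H|^2\quad(H\in\fa),\qquad\|\ad v\|\leqslant\delta|v|\quad(v\in\fp).
\end{equation}
We shall use three standard properties of an irreducible root system of rank $q$, reduced or not. The ratio of two root lengths is at most $2$. There are at least $q(q+1)/2$ positive roots. The coefficients of a positive root in the basis of simple roots belong to $\{0,\dots,6\}$.

The second property and the equality $n-q=\sum m_\alpha$ give $q\leqslant\sqrt{2n}$ and $n-q\geqslant n/2$. Taking the trace in \eqref{roots}, we get $q=\sum m_\alpha|\alpha|^2$, so that $\delta^2(n-q)/4\leqslant q\leqslant\delta^2(n-q)$. Consequently,
\begin{equation}\label{delta}
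\frac1n\leqslant\delta^2\leqslant\frac{12}{\sqrt n}.
\end{equation}

The next lemma plays the role of Lemma 2 in \cite{DK}. The orthogonal group is replaced by $K$, the subspace by $\fa$, and the power weight by
\[
J(H)=\prod_{\alpha\in\Sigma^+}\bigl(\sin\alpha(H)\bigr)^{m_\alpha}.
\]

\begin{lem}\label{descent}
There are a bounded open convex set $Q\subset\fa$ and a constant $c_X>0$ such that
\[
\int_Xf(x)\,dx=c_X\int_K\int_Qf(k\Exp H)J(H)\,dH\,dk,\quad f\in L^1(X).
\]
On $Q$, we have $|\Exp H|=|H|$ and $J>0$, and the function $-\log J(H)-|H|^2/2$ is convex. Moreover, the injectivity radius of $X$ is at least $\pi/(2\delta)$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the lattice $\{H\in\fa:\Exp H=o\}$. By a theorem of Sakai \cite{Sa}, the tangent cut locus of $o$ meets $\fa$ along the tangent cut locus of the flat torus $\fa/\Gamma$, that is, along the boundary of the Voronoi cell of $\Gamma$. Let $Q$ be the intersection of the interior of this cell with the open positive Weyl chamber. There is no conjugate point before the cut locus, so $0<\alpha(H)<\pi$ on $Q$ for all $\alpha\in\Sigma^+$.

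The Jacobian of $\Exp$ at $H$ is $\prod(\sin\alpha(H)/\alpha(H))^{m_\alpha}$, and the Jacobian of polar coordinates on $\fp$ is proportional to $\prod\alpha(H)^{m_\alpha}$. This gives the integral formula. The Hessian of $-\log J$ is $\sum m_\alpha\,\alpha\otimes\alpha/\sin^2\alpha(H)$, which dominates the identity by \eqref{roots}.

Finally, if $H\in\Gamma$, then $e^{\ad H}$ commutes with the Cartan involution, so that $e^{2\ad H}=I$ and $\alpha(H)\in\pi\mathbb Z$ for every root. The nonzero elements of $\Gamma$ therefore have length at least $\pi/\delta$.
\end{proof}

\subsection*{Lengths of Killing fields}
For $Y\in\fp$, let $Y^\#(x)=\frac d{ds}\exp(sY)x\big|_{s=0}$ be the associated Killing field, and let
\[
u_Y(x)=|Y|^2-|Y^\#(x)|^2=\bigl|(\Ad(g^{-1})Y)_\fk\bigr|^2,\quad x=go.
\]
This is a smooth nonnegative function on $X$. The same formula defines its lift to the universal cover.

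\begin{lem}\label{uY}
Let $Y\in\fp$. Then
\[
|\nabla u_Y|^2\leqslant4\|\ad Y\|^2u_Y,\qquad\Delta u_Y\geqslant2|Y|^2-6u_Y.
\]
If $\nu(x)=w(|x|^2)$, where $w$ is Lipschitz, piecewise smooth and nonincreasing, then
\[
-\langle\nabla\nu,\nabla u_Y\rangle\leqslant4\bigl|w'(|x|^2)\bigr|\,u_Y\quad\text{almost everywhere}.
\]
\end{lem}

\begin{proof}
Write $U=\Ad(g^{-1})Y=U_\fk+U_\fp$. For $W\in\fp$, the expansion of $e^{-s\ad W}U$ gives
\[
u_Y(g\Exp sW)=|U_\fk|^2-2s\langle W,[U_\fp,U_\fk]\rangle+s^2\bigl(|[W,U_\fp]|^2-|[W,U_\fk]|^2\bigr)+O(s^3).
\]
Hence $|\nabla u_Y|=2|[U,U_\fk]|\leqslant2\|\ad Y\|\,|U_\fk|$, and \eqref{killing} yields
\[
\Delta u_Y\geqslant2|U_\fp|^2-4|U_\fk|^2=2|Y|^2-6u_Y.
\]

Now let $x=\Exp v$, with $v$ in the interior of the injectivity domain. We have
\begin{equation}\label{sinus}
u_Y(\Exp sv)=|\sinh(s\ad v)Y|^2=\sum_ic_i\sin^2(s\theta_i),
\end{equation}
where $c_i\geqslant0$ and the $\theta_i\in[0,\pi]$ are the moduli of the eigenvalues of $\ad v$. Since $\theta\cos\theta\leqslant\sin\theta$ on $[0,\pi]$, the derivative of \eqref{sinus} at $s=1$ is at most $2u_Y(x)$. This means that $\langle\nabla|x|^2,\nabla u_Y\rangle\leqslant4u_Y$ outside the cut locus, which is a null set.
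\end{proof}

\subsection*{A family of weights}
For $j\in\mathbb Z$, we set $\tau_j=4^{-j}$. For $j\geqslant-1$, we set
\[
I_j=[n\tau_j,4n\tau_j],\qquad a_j=\begin{cases}1/(32\tau_j)&\text{if }j\geqslant3,\\0&\text{if }j\leqslant2.\end{cases}
\]
The parameter $t\in I_j$ stands for the square of a radius. By \eqref{BG}, these intervals cover $]0,(\operatorname{diam}X)^2]$. When $j$ is fixed, we simply write $\tau$ and $a$. Note that
\begin{equation}\label{atau}
\tau\leqslant4,\qquad a\tau\leqslant\frac1{32},\qquad1+2a\geqslant\frac1{16\tau}.
\end{equation}
For $t\in I_j$, we consider the weight
\[
\nu_t(x)=e^{-a|x|^2}\min\bigl(1,e^{-2(|x|^2-t)/\tau}\bigr).
\]
It is at least $e^{-at}$ on $B(o,\sqrt t)$, and the next lemma shows that this ball carries a fixed proportion of its mass.

\begin{lem}\label{mass}
For $j\geqslant-1$ and $t\in I_j$, we have $\int_X\nu_t\leqslant4e^{-at}V(\sqrt t)$.
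\end{lem}

\begin{proof}
Let $B=B(o,\sqrt t)$. Since $t\geqslant n\tau$, \eqref{BG} gives $V(\sqrt{t+y\tau})\leqslant e^{y/2}V(\sqrt t)$ for $y\geqslant0$. Therefore
\[
\int_{X\setminus B}\nu_t\leqslant e^{-at}\int_0^{+\infty}2e^{-2y}V(\sqrt{t+y\tau})\,dy\leqslant\frac43e^{-at}V(\sqrt t).
\]
It remains to see that $\int_Be^{-a|x|^2}\leqslant2e^{-at}V(\sqrt t)$, which is clear if $a=0$.

Assume that $j\geqslant3$, so that $t\leqslant n/6$ and $at\leqslant n/8$. Let $S=\sum_iu_{Y_i}$, where $(Y_i)$ is an orthonormal basis of $\fp$. By \eqref{sinus} and \eqref{killing}, we have $S(x)\leqslant|x|^2$. Lemma \ref{uY} then gives $\Delta S\geqslant2n-6t\geqslant n$ on $B$. With $\nu=(e^{-a|x|^2}-e^{-at})_+$, Green's formula and the same lemma yield
\[
n\int_X\nu\leqslant\int_X\nu\,\Delta S=-\int_X\langle\nabla\nu,\nabla S\rangle\leqslant4at\int_Be^{-a|x|^2}\leqslant\frac n2\int_Be^{-a|x|^2}.
\]
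As $\int_X\nu=\int_Be^{-a|x|^2}-e^{-at}V(\sqrt t)$, the lemma follows.
\end{proof}

\section{Decay of the spherical functions}\label{decay}

Let $\widetilde X=\widetilde G/\widetilde K$ be the universal cover of $X$, with $\widetilde G$ simply connected. We recall the Cartan-Helgason theorem (see Chapter V, \S4 in \cite{He2} and Chapter II, \S4 in \cite{He3}). The space $L^2(\widetilde X)$ is the sum of pairwise inequivalent irreducible subspaces $\mathcal H_\lambda$, indexed by their highest weights
\[
\lambda\in\Lambda=\mathbb N\omega_1+\dots+\mathbb N\omega_q\subset\fa,\qquad\mathbb N=\{0,1,2,\dots\}.
\]
Here $\omega_i$ has a positive scalar product with the $i$-th simple root and is orthogonal to the other simple roots. On $\mathcal H_\lambda$, the operator $-\Delta$ is multiplication by
\[
c_\lambda=|\lambda|^2+2\langle\lambda,\rho\rangle.
\]
The subspace $L^2(X)$ is invariant, so it is the sum of some of the $\mathcal H_\lambda$.

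Let $\pi_\lambda$ be the corresponding unitary representation, $v_\lambda$ a $\widetilde K$-fixed unit vector and $e_\lambda$ a unit highest weight vector. One has $\langle v_\lambda,e_\lambda\rangle\neq0$, and we define $F_\lambda\in\mathcal H_\lambda$ by
\[
F_\lambda(go)=\frac{\langle\pi_\lambda(g)v_\lambda,e_\lambda\rangle}{\langle v_\lambda,e_\lambda\rangle}.
\]
Then
\begin{equation}\label{F}
F_\lambda(o)=1,\qquad Y^\#F_\lambda=i\langle\lambda,Y\rangle F_\lambda\quad(Y\in\fa),\qquad\varphi_\lambda(x)=\int_{\widetilde K}F_\lambda(kx)\,dk.
\end{equation}
This representation of $\varphi_\lambda$ was used by Clerc \cite{Cl} to study its asymptotics on a fixed space. The first two assertions below are classical in that context. The third one is what makes uniform estimates possible.

\begin{lem}\label{highest}
Let $\lambda,\lambda'\in\Lambda$. On $\widetilde X$, we have $F_{\lambda+\lambda'}=F_\lambda F_{\lambda'}$ and $|F_\lambda|\leqslant1$. If $\lambda\neq0$, then
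\[
|F_\lambda|\leqslant\exp\Bigl(-\frac{u_\lambda}{2\|\ad\lambda\|}\Bigr).
\]
\end{lem}

\begin{proof}
We extend $\pi_\lambda$, the function $g\mapsto F_\lambda(go)$ and the Cartan involution $\sigma$ holomorphically to the complexification of $\widetilde G$. The real form with Lie algebra $\fk+i\fp$ has an Iwasawa decomposition $\overline N\exp(i\fa)\widetilde K$. The operators $\pi_\lambda(\bar n)^*$ and $\pi_\lambda(\sigma(\bar n))$ fix $e_\lambda$ for $\bar n\in\overline N$. Hence, for $g=\bar n\exp(-iH)k$,
\[
F_\lambda(go)=e^{\langle\lambda,H\rangle},\qquad\langle\pi_\lambda(g\sigma(g)^{-1})e_\lambda,e_\lambda\rangle=e^{2\langle\lambda,H\rangle}.
\]
The identities $F_{\lambda+\lambda'}=F_\lambda F_{\lambda'}$ and $F_\lambda(go)^2=\langle\pi_\lambda(g\sigma(g)^{-1})e_\lambda,e_\lambda\rangle$ thus hold on a real form, and then everywhere. Since $\pi_\lambda$ is unitary on $\widetilde G$, we get $|F_\lambda|\leqslant1$ on $\widetilde X$.

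Let $F=F_\lambda$ and $u=u_\lambda$. We compute the Laplacian of $F^2=F_{2\lambda}$ in two ways. As $c_{2\lambda}-2c_\lambda=2|\lambda|^2$, we find
\[
\langle\nabla F,\nabla F\rangle=-|\lambda|^2F^2,
\]
the scalar product being extended bilinearly. Where $F\neq0$, write $\nabla F/F=-\nabla b+i\Theta$, with $b=-\log|F|$ and $\Theta$ a real vector field. The last identity and \eqref{F} give
\[
|\Theta|^2=|\lambda|^2+|\nabla b|^2,\qquad\langle\Theta,\lambda^\#\rangle=|\lambda|^2.
\]
By the Cauchy-Schwarz inequality, $|\lambda|^4\leqslant(|\lambda|^2+|\nabla b|^2)(|\lambda|^2-u)$, whence $u\leqslant|\nabla b|^2$.

Now let $0<c<1/(2\|\ad\lambda\|)$ and let $x_0$ be a point where $|F|e^{cu}$ is maximal. At this point, $F\neq0$ and $\nabla b=c\nabla u$. By Lemma \ref{uY},
\[
u(x_0)\leqslant c^2|\nabla u(x_0)|^2\leqslant4c^2\|\ad\lambda\|^2u(x_0),
\]
which forces $u(x_0)=0$. The maximum is thus $|F(x_0)|\leqslant1$, and we let $c$ tend to $1/(2\|\ad\lambda\|)$.
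\end{proof}

\begin{pr}\label{modulus}
Let $N\geqslant1$ and $n\geqslant(24N)^2$. For $j\geqslant-1$, $t\in I_j$ and $\mathcal H_\lambda\subset L^2(X)$, we have
\[
\int_X|F_\lambda|\,\nu_t\leqslant C(N)\bigl(1+\tau\langle\lambda,\rho\rangle\bigr)^{-N}\int_X\nu_t.
\]
\end{pr}

\begin{proof}
We may assume that $\lambda=\sum\lambda_i\omega_i\neq0$. Put
\[
u=\sum_i\frac{\lambda_i\,u_{\omega_i}}{2\|\ad\omega_i\|},\qquad P=\sum_i\frac{\lambda_i|\omega_i|^2}{\|\ad\omega_i\|}.
\]
Lemma \ref{highest}, applied to each $\omega_i$, gives $|F_\lambda|\leqslant e^{-u}$ on $\widetilde X$, hence on $X$.

The nonzero numbers $\alpha(\omega_i)$, $\alpha\in\Sigma^+$, are at least one sixth of their maximum $\|\ad\omega_i\|$. By \eqref{roots}, it follows that $|\omega_i|^2\geqslant\|\ad\omega_i\|\langle\omega_i,\rho\rangle/3$, so that
\begin{equation}\label{P}
P\geqslant\langle\lambda,\rho\rangle/3.
\end{equation}
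Lemma \ref{uY}, the Cauchy-Schwarz inequality and \eqref{roots} give
\[
\Delta u\geqslant P-6u,\qquad|\nabla u|^2\leqslant\Bigl(\sum_i\lambda_i\sqrt{u_{\omega_i}}\Bigr)^2\leqslant2u\sum_i\lambda_i\|\ad\omega_i\|\leqslant2\delta^2Pu.
\]
The same lemma and \eqref{atau} give
\[
-\langle\nabla\nu_t,\nabla u\rangle\leqslant4\Bigl(a+\frac2\tau\Bigr)u\,\nu_t\leqslant\frac9\tau u\,\nu_t.
\]

Let $\Psi(s)=\int_Xe^{-su}\nu_t$ for $s\geqslant0$. By Green's formula,
\[
\int_X(\Delta u-s|\nabla u|^2)e^{-su}\nu_t=-\int_Xe^{-su}\langle\nabla\nu_t,\nabla u\rangle.
\]
We insert the three previous inequalities and use $6\leqslant24/\tau$ to obtain
\[
P\,\Psi(s)\leqslant-\Bigl(\frac{33}\tau+2\delta^2Ps\Bigr)\Psi'(s).
\]
Integration over $[0,1]$ yields
\[
\Psi(1)\leqslant\Psi(0)\Bigl(1+\frac{\tau P}{33\kappa}\Bigr)^{-\kappa},\qquad\kappa=\frac1{2\delta^2}.
\]
The right-hand side is a decreasing function of $\kappa$, and $\kappa\geqslant\sqrt n/24\geqslant N$ by \eqref{delta}. We may therefore replace $\kappa$ by $N$, and \eqref{P} finishes the proof.
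\end{proof}

\begin{proof}[Proof of Theorem \ref{sph}]
Choose $j$ such that $t=r^2\in I_j$, so that $\tau\geqslant r^2/(4n)$. By \eqref{F} and the invariance of the ball under $K$,
\[
\int_{B(o,r)}|\varphi_\lambda|\leqslant\int_{B(o,r)}|F_\lambda|\leqslant e^{at}\int_X|F_\lambda|\,\nu_t.
\]
The result now follows from Proposition \ref{modulus} and Lemma \ref{mass}.
\end{proof}

\section{$L^2$ and $L^p$ estimates for smoothed averages}\label{smooth}

We fix a smooth, nonincreasing and log-concave function $\chi$ on $\mathbb R$, equal to $1$ on $]-\infty,0]$ and to $0$ on $[1,+\infty[$. One may take the tail function of the log-concave probability density proportional to $e^{-1/(y(1-y))}$ on $]0,1[$. Given $j\geqslant-1$ and $t>0$, we set
\[
w_t(x)=e^{-a|x|^2}\chi\Bigl(\frac{|x|^2-t}\tau\Bigr),\qquad Z(t)=\int_Xw_t.
\]
For $t\in I_j$, we define the average
\[
A_{j,t}f(go)=\frac1{Z(t)}\int_Xf(gx)w_t(x)\,dx.
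\]
We have $w_t\geqslant e^{-at}$ on $B(o,\sqrt t)$, as well as $w_t\leqslant e^2\nu_t$ and $w_{t+\tau}\leqslant e^4\nu_t$. Lemma \ref{mass} therefore gives, for $t\in I_j$,
\begin{equation}\label{Z}
\int_X\nu_t\leqslant4Z(t),\qquad Z(t+\tau)\leqslant CZ(t),\qquad Z(t)\leqslant30e^{-at}V(\sqrt t).
\end{equation}
The kernel of $A_{j,t}$ is a nonincreasing function of the distance and has integral one, so $A_{j,t}$ is a mixture of ball averages. Together with \eqref{Z}, this shows that
\begin{equation}\label{compare}
\sup_{j,\,t\in I_j}A_{j,t}|f|\leqslant\M f\leqslant30\sup_{j,\,t\in I_j}A_{j,t}|f|.
\end{equation}

\subsection*{The Hilbertian estimate}
The operator $A_{j,t}$ commutes with $G$. It thus acts on each $\mathcal H_\lambda\subset L^2(X)$ as a scalar, namely
\[
\mu_t(\lambda)=A_{j,t}F_\lambda(o)=\frac1{Z(t)}\int_XF_\lambda\,w_t.
\]

\begin{pr}\label{L2}
Let $N\geqslant1$ be an integer and $n\geqslant(48N)^2$. For $j\geqslant-1$, $t\in I_j$ and $\mathcal H_\lambda\subset L^2(X)$, we have
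\[
|\mu_t(\lambda)|\leqslant C(N)(1+\tau c_\lambda)^{-N}.
\]
\end{pr}

\begin{proof}
Assume that $\lambda\neq0$ and put $y=\tau\langle\lambda,\rho\rangle$, so that $\tau c_\lambda=\tau|\lambda|^2+2y$. Proposition \ref{modulus} and \eqref{Z} give
\begin{equation}\label{first}
|\mu_t(\lambda)|\leqslant C(N)(1+y)^{-2N}.
\end{equation}

\emph{Large radii.} Suppose that $24n\delta^2\tau>1$. Since $0\leqslant\alpha(\lambda)\leqslant\delta|\lambda|$ for all $\alpha\in\Sigma^+$, we deduce from \eqref{roots} that $|\lambda|\leqslant2\delta\langle\lambda,\rho\rangle$. Hence, by \eqref{delta},
\[
\tau|\lambda|^2\leqslant\frac{4\delta^2y^2}\tau\leqslant96\,n\delta^4y^2\leqslant Cy^2,
\]
and \eqref{first} is enough.

\emph{Small radii.} Suppose that $24n\delta^2\tau\leqslant1$. In view of \eqref{first}, it suffices to prove that
\begin{equation}\label{second}
|\mu_t(\lambda)|\leqslant C(N)(\tau|\lambda|^2)^{-N}.
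\end{equation}
By \eqref{delta}, we have $\tau\leqslant1/24$, so that $j\geqslant3$ and $a=1/(32\tau)$. On the support of $w_{t+\tau}$, we have $|x|^2\leqslant6n\tau\leqslant1/(4\delta^2)$. By Lemma \ref{descent}, we may use there the normal coordinates $x=\Exp v$, with $|v|\leqslant1/(2\delta)$.

Let $Y=\lambda/|\lambda|$. The differential of $\Exp$ at $v$ is $(\exp v)_*\frac{\sinh\ad v}{\ad v}$, and $Y^\#(\Exp v)=(\exp v)_*\cosh(\ad v)Y$. The flow of $Y^\#$ is thus given by
\[
v'=h(\ad v)Y,\qquad h(z)=z\coth z.
\]
The function $h$ is holomorphic in the disc of radius $\pi$, and $\|\ad v\|\leqslant\delta|v|\leqslant1/2$. Therefore, the $i$-th differential of $v\mapsto h(\ad v)Y$ has norm at most $C(i)\delta^i$. By induction, $|v^{(i)}|\leqslant C(i)\delta^{i-1}$ along the flow for $i\geqslant1$.

Set $\xi=\langle v,Y\rangle$. Since $h(\ad v)$ is symmetric and fixes $v$, and since $\delta^2\tau\leqslant1$, we get
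\[
Y^\#|x|^2=2\xi,\qquad\bigl|(Y^\#)^i|x|^2\bigr|\leqslant C(i)\delta^{i-2}\leqslant C(i)\tau^{1-i/2}\quad(i\geqslant2).
\]
The $i$-th derivative of $w_t$ with respect to the variable $|x|^2$ is bounded by $C(i)\tau^{-i}w_{t+\tau}$. The chain rule then gives
\begin{equation}\label{chain}
\bigl|(Y^\#)^{2N}w_t\bigr|\leqslant C(N)\,\tau^{-N}\Bigl(1+\frac{\xi^{2N}}{\tau^N}\Bigr)w_{t+\tau}.
\end{equation}

We next estimate the moments of $\xi$. As $\chi$ is nonincreasing, we have $-\xi\,Y^\#w_{t+\tau}\geqslant2a\xi^2w_{t+\tau}$. Killing fields are divergence free and $|Y^\#\xi|\leqslant C$, so for $i\geqslant1$,
\[
2a\int_X\xi^{2i}w_{t+\tau}\leqslant-\int_X\xi^{2i-1}\,Y^\#w_{t+\tau}\leqslant C(2i-1)\int_X\xi^{2i-2}w_{t+\tau}.
\]
Hence $\int_X\xi^{2N}w_{t+\tau}\leqslant C(N)\tau^NZ(t+\tau)$. By \eqref{chain} and \eqref{Z},
\[
\bigl\|(Y^\#)^{2N}w_t\bigr\|_1\leqslant C(N)\tau^{-N}Z(t).
\]
Finally, \eqref{F} and $2N$ integrations by parts give
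\[
|\lambda|^{2N}Z(t)\,|\mu_t(\lambda)|=\Bigl|\int_XF_\lambda\,(Y^\#)^{2N}w_t\Bigr|.
\]
Since $|F_\lambda|\leqslant1$, this proves \eqref{second}.
\end{proof}

\subsection*{The crude estimate}
For a probability measure $\sigma$ on $\fa$ with bounded support, we put
\[
A_\sigma f(go)=\int_K\int_\fa f(gk\Exp H)\,d\sigma(H)\,dk.
\]
By Lemma \ref{descent}, we have $A_{j,t}=A_{\sigma_t}$, where $\sigma_t$ is the probability measure on $Q$ with density proportional to $w_t(\Exp H)J(H)$. We denote by $W_1\leqslant W_2$ the usual Wasserstein distances on $\fa$. The next lemma shows that the mean over $K$ gains a factor $\sqrt n$.

\begin{lem}\label{gain}
Let $1<p\leqslant2$. For every smooth function $f$ on $X$, we have
\[
\|A_\sigma f-A_{\sigma'}f\|_p\leqslant\frac{W_1(\sigma,\sigma')}{\sqrt n}\,\|\nabla f\|_p.
\]
\end{lem}

\begin{proof}
For $W\in\fa$, let $\partial_Wf(g)=\frac d{ds}f(g\Exp sW)\big|_{s=0}$, a function on $G$. Since $K$ acts irreducibly on $\fp$, the invariant quadratic form $z\mapsto\int_K\langle z,\Ad(k)W\rangle^2dk$ is equal to $|z|^2|W|^2/n$. As $p\leqslant2$, it follows that
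\[
\|\partial_Wf\|^p_{L^p(G)}=\int_G\int_K|\partial_Wf(gk)|^p\,dk\,dg\leqslant\Bigl(\frac{|W|}{\sqrt n}\Bigr)^p\|\nabla f\|_p^p.
\]
For $H,H'\in\fa$ and $W=H-H'$, the commutativity of $\fa$ gives
\[
f(gk\Exp H)-f(gk\Exp H')=\int_0^1\partial_Wf\bigl(gk\exp(H'+sW)\bigr)\,ds.
\]
By the right invariance of the Haar measure, this function of $g$ has $L^p$ norm at most $|H-H'|\,n^{-1/2}\|\nabla f\|_p$. We conclude by integrating with respect to $dk$ and to an optimal coupling of $\sigma$ and $\sigma'$.
\end{proof}

It remains to bound the length of the curve $t\mapsto\sigma_t$. We deduce this from the Pr\'ekopa-Leindler inequality, by an argument modelled on those of Maurey \cite{Ma} and of Bobkov and Ledoux \cite{BL}.

\begin{pr}\label{Lp}
Let $1<p\leqslant2$ and $j\geqslant-1$. There is an increasing homeomorphism $\ell:I_j\to[0,1]$ such that, for all $t,t'\in I_j$ and every smooth $f$,
\begin{align*}
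\|A_{j,t}f-A_{j,t'}f\|_p&\leqslant C\sqrt\tau\,|\ell(t)-\ell(t')|\,\|\nabla f\|_p,\\
\|A_{j,t}f-f\|_p&\leqslant C\sqrt\tau\,\|\nabla f\|_p.
\end{align*}
\end{pr}

\begin{proof}
The measure $\sigma_t$ is supported in the ball of radius $\sqrt{5n\tau}$. The second inequality thus follows from Lemma \ref{gain}, with $\sigma'$ the Dirac mass at the origin.

For the first one, write $c_Xw_t(\Exp H)J(H)\mathbf 1_Q(H)=e^{-\Phi(H,t)}$, so that $Z(t)=\int_\fa e^{-\Phi(H,t)}dH$. Let $\beta=1+2a$. The function $-\log\chi$ is convex and nondecreasing. By Lemma \ref{descent}, the function $\Phi(H,t)-\beta|H|^2/2$ is therefore jointly convex in $(H,t)$. For $t<t'$ and $\bar t=(t+t')/2$, we get
\[
\Phi\Bigl(\frac{H+H'}2,\bar t\Bigr)\leqslant\frac{\Phi(H,t)+\Phi(H',t')}2-\frac\beta8|H-H'|^2.
\]
Let $\psi,\psi'$ be continuous functions on $\overline Q$ such that $\psi(H)+\psi'(H')\leqslant\beta|H-H'|^2/4$ for all $H,H'$. The Pr\'ekopa-Leindler inequality gives
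\[
Z(t)Z(t')\int e^\psi d\sigma_t\int e^{\psi'}d\sigma_{t'}\leqslant Z(\bar t)^2.
\]
Put $L=\log Z$. Jensen's inequality and the Kantorovich duality theorem \cite{Vi} now yield
\[
\frac\beta4W_2(\sigma_t,\sigma_{t'})^2\leqslant2L(\bar t)-L(t)-L(t').
\]
In particular, the smooth function $L$ is concave, and the right-hand side is at most $\frac12(t'-t)(L'(t)-L'(t'))$.

We define a continuous increasing function on $I_j$ by
\[
\ell_0(t)=\frac t{n\tau}-\tau L'(t).
\]
Since $\beta\geqslant1/(16\tau)$ by \eqref{atau}, we obtain
\[
W_2(\sigma_t,\sigma_{t'})^2\leqslant32\,n\tau\cdot\frac{t'-t}{n\tau}\cdot\tau\bigl(L'(t)-L'(t')\bigr)\leqslant8n\tau\bigl(\ell_0(t')-\ell_0(t)\bigr)^2.
\]
Moreover, $0\leqslant\tau L'(t)\leqslant\|\chi'\|_\infty Z(t+\tau)/Z(t)\leqslant C$ by \eqref{Z}. The interval $\ell_0(I_j)$ thus has length at most $C$. We map it affinely onto $[0,1]$ to get $\ell$, and Lemma \ref{gain} gives the first inequality.
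\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $1<p\leqslant2$, let $p'$ be the conjugate exponent, and let $N$ be the smallest integer such that $N\geqslant p'^2$. We first build a dyadic decomposition whose pieces vanish to order $N$ at frequency zero. For $k\in\mathbb Z$ and $s=\tau_k$, we put
\[
D_k=T_{s/2}-T_{7s/2},\qquad E_k=T_{s/2}\sum_{i=0}^N(I-T_{4s})^i(I-T_s)^{N-i}.
\]
Then $E_kD_k=(I-T_{\tau_{k-1}})^{N+1}-(I-T_{\tau_k})^{N+1}$, so that
\begin{equation}\label{resol}
\sum_{k\in\mathbb Z}E_kD_kf=f-\int_Xf\quad\text{in }L^p(X).
\end{equation}
We have $|D_kf|^2\leqslant C\int_{s/2}^{7s/2}y|\Delta T_yf|^2dy$, and these intervals have bounded overlap. Proposition \ref{heat} gives
\begin{equation}\label{LP}
\Bigl\|\Bigl(\sum_k|D_kf|^2\Bigr)^{\frac12}\Bigr\|_p\leqslant C(p)\|f\|_p.
\end{equation}
The operator $E_k$ is a linear combination of operators $T_y$ with $y\geqslant\tau_k/2$, the sum of the moduli of the coefficients being at most $(N+1)2^N$. Hence
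\begin{equation}\label{E}
|E_kf|\leqslant C(p)T^*f,\qquad\sqrt{\tau_k}\,\|\nabla E_kf\|_p+\tau_k\|\Delta E_kf\|_p\leqslant C(p)\|f\|_p.
\end{equation}

We write $R_{j,t}=A_{j,t}-T_{\tau_j}$. In the following lemma, the two estimates of Section \ref{smooth} are played against each other.

\begin{lem}\label{block}
Let $n\geqslant(48N)^2$. For all $j\geqslant-1$ and $l\in\mathbb Z$, we have
\[
\Bigl\|\sup_{t\in I_j}|R_{j,t}E_{j+l}f|\Bigr\|_p\leqslant C(p)\,2^{-|l|}\|f\|_p.
\]
\end{lem}

\begin{proof}
Assume that $\|f\|_p=1$. For $s\in[0,1]$, put $h_s=R_{j,t}E_{j+l}f$ with $t=\ell^{-1}(s)$. Proposition \ref{Lp} and \eqref{E} give
\begin{equation}\label{lip}
\|h_s-h_{s'}\|_p\leqslant C(p)2^l|s-s'|.
\end{equation}
For each $x$, the function $s\mapsto h_s(x)$ is continuous. Consequently, for every integer $m_0\geqslant0$,
\[
\sup_s|h_s|\leqslant\Bigl(\sum_{i=0}^{2^{m_0}}|h_{i2^{-m_0}}|^p\Bigr)^{\frac1p}+\sum_{m>m_0}\Bigl(\sum_{i=1}^{2^m}|h_{i2^{-m}}-h_{(i-1)2^{-m}}|^p\Bigr)^{\frac1p}.
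\]
Taking norms and using \eqref{lip}, we get
\begin{equation}\label{chaining}
\Bigl\|\sup_s|h_s|\Bigr\|_p\leqslant C(p)\Bigl(2^{m_0/p}\sup_s\|h_s\|_p+2^l2^{-m_0/p'}\Bigr).
\end{equation}

Let $l<0$. By Proposition \ref{Lp} and \eqref{E},
\[
\|h_s\|_p\leqslant C\sqrt{\tau_j}\,\|\nabla E_{j+l}f\|_p+\tau_j\|\Delta E_{j+l}f\|_p\leqslant C(p)2^l,
\]
and we take $m_0=0$ in \eqref{chaining}.

Let now $l\geqslant0$. On $\mathcal H_\lambda$, the operator $E_{j+l}$ is a scalar of modulus at most $(N+1)(4^{1-l}\tau_jc_\lambda)^N$. By Proposition \ref{L2}, the operator $R_{j,t}$ is a scalar of modulus at most $C(N)(1+\tau_jc_\lambda)^{-N}$. Therefore
\[
\|R_{j,t}E_{j+l}\|_{L^2\to L^2}\leqslant C(N)4^{-Nl},\qquad\|R_{j,t}E_{j+l}\|_{L^1\to L^1}\leqslant C(N),
\]
the second bound being trivial. The Riesz-Thorin theorem and the choice of $N$ give
\[
\|h_s\|_p\leqslant C(p)2^{-4Nl/p'}\leqslant C(p)2^{-4lp'}.
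\]
We take $m_0=\lceil2lp'\rceil$ in \eqref{chaining}. Both terms are then bounded by $C(p)2^{-l}$.
\end{proof}

To pass from one interval $I_j$ to all of them, we use the almost orthogonality argument of Carbery \cite{Ca}, which originates in the work of Nagel, Stein and Wainger \cite{NSW}.

\begin{proof}[Proof of Theorem \ref{main}]
Since $\M$ is a contraction on $L^\infty(X)$, we may assume by interpolation that $1<p\leqslant2$. Let $\mathfrak m\geqslant1$ be the norm of $\M$ on $L^p(X)$. By \eqref{BG} and the Vitali covering lemma, $\M$ is of weak type $(1,1)$ with constant $3^n$, so that $\mathfrak m\leqslant C(p)3^n$. This proves the theorem for $n<(48N)^2$, and shows that $\mathfrak m$ is always finite.

Assume that $n\geqslant(48N)^2$. We let $j$ run over a finite set of integers $\geqslant-1$, and $t$ over a finite subset of $I_j$. No constant will depend on these sets. For $l\in\mathbb Z$, consider the linear operator
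\[
\mathcal S_l:(g_j)_j\longmapsto(R_{j,t}E_{j+l}g_j)_{j,t}.
\]
By Lemma \ref{block}, its norm from $L^p(\ell^p_j)$ to $L^p(\ell^p_j(\ell^\infty_t))$ is at most $C(p)2^{-|l|}$. On the other hand, with $g=\max_j|g_j|$, \eqref{compare} and \eqref{E} give
\[
|R_{j,t}E_{j+l}g_j|\leqslant C(p)\bigl(\M T^*g+T^*T^*g\bigr).
\]
Its norm from $L^p(\ell^\infty_j)$ to $L^p(\ell^\infty_j(\ell^\infty_t))$ is thus at most $C(p)\mathfrak m$. By complex interpolation,
\[
\|\mathcal S_l\|_{L^p(\ell^2_j)\to L^p(\ell^2_j(\ell^\infty_t))}\leqslant C(p)\,2^{-|l|p/2}\,\mathfrak m^{1-p/2}.
\]

The operators $R_{j,t}$ annihilate the constants, so \eqref{resol} gives $R_{j,t}f=\sum_lR_{j,t}E_{j+l}D_{j+l}f$. We apply the last estimate to $g_j=D_{j+l}f$ and use \eqref{LP}. This yields
\begin{align*}
\Bigl\|\max_{j,t}|R_{j,t}f|\Bigr\|_p&\leqslant\sum_{l\in\mathbb Z}\Bigl\|\Bigl(\sum_j\max_t|R_{j,t}E_{j+l}D_{j+l}f|^2\Bigr)^{\frac12}\Bigr\|_p\\
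&\leqslant C(p)\,\mathfrak m^{1-p/2}\|f\|_p.
\end{align*}
By monotone convergence and continuity in $t$, the same bound holds for the supremum over all $j\geqslant-1$ and $t\in I_j$. We apply it to $|f|$ and use \eqref{compare} and Proposition \ref{heat} to get
\[
\mathfrak m\leqslant C(p)\bigl(1+\mathfrak m^{1-p/2}\bigr).
\]
Since $1\leqslant\mathfrak m<+\infty$, we conclude that $\mathfrak m\leqslant(2C(p))^{2/p}$.
\end{proof}

\section{Application to products and to group actions}\label{appl}

\begin{proof}[Proof of Theorem \ref{app}]
(i) Let $X'$ and $X''$ be homogeneous Riemannian manifolds, with maximal operators $\M'$ and $\M''$. The section at height $y''$ of the ball $B=B((x',x''),r)$ is a ball of $X'$ centered at $x'$, whose volume is a nonincreasing function of $d(x'',y'')$. Hence
\[
\frac1{|B|}\int_B|f|\leqslant\int_{X''}\M'\bigl(f(\cdot,y'')\bigr)(x')\,w\bigl(d(x'',y'')\bigr)\,dy'',
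\]
where $w$ is nonincreasing and the kernel has integral one. This kernel is a mixture of normalized balls of $X''$, so the maximal function of $f$ on $X'\times X''$ is at most $\M''\M'f$. We iterate this inequality, and we use Theorem \ref{main} on each $X_i$ and Stein's theorem on $\mathbb R^d$.

(ii) Denote the group by $U$ and the maximal function in the statement by $\M_\Omega f$. For $\omega\in\Omega$, let $f_\omega(g)=f(g\omega)$. Since $B(e,r)g=B(g,r)$, we have $\M_\Omega f(g\omega)=\M f_\omega(g)$. The invariance of the measure and Theorem \ref{main} then give
\[
\|\M_\Omega f\|^p_{L^p(\Omega)}=\int_\Omega\|\M f_\omega\|^p_{L^p(U)}\,d\omega\leqslant C(p)^p\int_\Omega\|f_\omega\|^p_{L^p(U)}\,d\omega=C(p)^p\|f\|^p_{L^p(\Omega)}.\qedhere
\]
\end{proof}

\begin{rem}
Irreducibility enters the proof of Theorem \ref{main} in two essential places. It makes $\delta$ small in \eqref{delta}, which is the source of the high order of decay, and it produces the factor $\sqrt n$ in Lemma \ref{gain}. Flat tori, the unitary groups $U(m)$ and products with an unbounded number of factors are not covered by our argument.
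\end{rem}

\end{document}
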